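\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Li}{Li}

\title[A Quantitative Shafarevich Theorem]{A Quantitative Shafarevich Theorem with an Application to Counting Solvable Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

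\begin{document}

\begin{abstract}
Let $G$ be a nontrivial finite solvable group and $k$ a number field. We prove that $k$ has $\gg X(\log X)^{b(k,G)-1}$ extensions with group $G$ whose ramified primes have product of norm at most $X$. This is the lower bound predicted by Malle's conjecture in this ordering, with the predicted power of $\log X$. The result is unconditional, and it also holds for solvable groups with a Galois action.

The proof rests on a lifting theorem, in which the obstructions to all later embedding problems are controlled on average. Assuming the $\ell$-torsion conjecture and a zero-free half-plane, the same theorem gives Malle's exponent in the discriminant ordering for every solvable permutation group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a finite Galois extension $L/k$ of number fields, let $\rad(L/k)$ be the product of the norms of the primes of $k$ that ramify in $L$. For a finite group $G\ne1$, put
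\[
N_k^{\rad}(G;X):=\#\{L/k:\Gal(L/k)\cong G,\ \rad(L/k)\le X\}.
\]
Let $b(k,G)$ be the number of nontrivial conjugacy classes of $G$, taken up to the powering action of the cyclotomic character of $k$. In this ordering, Malle's conjecture \cite{Mal} predicts that the extensions linearly disjoint from $k(\mu_{|G|})$ number $\sim cX(\log X)^{b(k,G)-1}$; see \cite{KP,LS}.

For abelian $G$, class field theory supplies a generating Dirichlet series. Tauberian theorems then give the main term, and in work of Alberts \cite{Alb25} they give square root savings for several cyclic groups ordered by discriminant. No usable series is known for a general solvable group. Shafarevich's theorem \cite{Sha} shows that $G$-extensions exist, but does not say how many there are. Our goal is to prove that there are at least as many as predicted.

\begin{theorem}\label{thm:main}
Let $k$ be a number field and $G\neq1$ a finite solvable group. For all large $X$,
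\[
N_k^{\rad}(G;X)\gg_{k,G}X(\log X)^{b(k,G)-1}.
\]
With a different constant, this remains true if $L$ is required to be linearly disjoint from a given finite extension of $k$ and totally split at a given finite set of places.
\end{theorem}

Asymptotics in this ordering are known for abelian groups \cite{Woo}, for $S_3$ over $\Q$ \cite{ST}, and for some nilpotent groups \cite{KP}; see also \cite{AB}. For an arbitrary solvable group, the best earlier lower bound that we know comes from fixing one $G$-extension and twisting it by an abelian normal subgroup \cite{Alb21,AO}. That method sees only the conjugacy classes inside the subgroup. For example, for $G=\mathrm{GL}_2(\mathbb F_3)$ over $\Q$ it gives $\gg X$, while Theorem \ref{thm:main} gives $\gg X(\log X)^5$.

\begin{remark}
We prove no matching upper bound. Such a bound would require control of torsion in class groups that is not available for general solvable groups.
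\end{remark}

\subsection{Groups with a Galois action}
Extensions that meet $k(\mu_{|G|})$ can be more numerous than the others \cite{KP,Wan}. They are accounted for by the twisted form of Malle's conjecture \cite{Alb21,LS}, and we prove the lower bound in that generality.

Let $\Gamma=\Gal(\bar k/k)$ act continuously on $G$. Let $b(k,G)$ be the number of orbits of $G\rtimes\Gamma$ on the nontrivial elements of $G(-1):=\Hom(\widehat\Z(1),G)$. For a cocycle $\rho\in Z^1(\Gamma,G)$, let $\rad(\rho)$ be the product of the norms of the primes at which $\rho$ is nontrivial on some inertia group.

\begin{theorem}\label{thm:twisted}
Let $G\ne1$ be a finite solvable group with a continuous action of $\Gamma$. Fix a finite extension $k'/k$ and a finite set of places. For all large $X$ there are $\gg X(\log X)^{b(k,G)-1}$ cocycles $\rho\in Z^1(\Gamma,G)$ that have $\rad(\rho)\le X$, map $\Gal(\bar k/k')$ onto $G$, and are cohomologically trivial at the given places.
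\end{theorem}

Theorem \ref{thm:main} is the case of the trivial action. For another case, let $N\ne1$ be a solvable normal subgroup of any finite group $G$, and let $\rho_0:\Gamma\to G$ be a homomorphism that is surjective modulo $N$. Let $\Gamma$ act on $N$ by conjugation through $\rho_0$. The products $\rho\rho_0$ then give $N_k^{\rad}(G;X)\gg X(\log X)^{b(k,N)-1}$. This covers the larger exponents that come from cyclotomic subfields.

\subsection{Ordering by discriminant}
Let $G\le S_d$ be transitive with $d\ge2$, and let $a(G)$ be the least value of $d-\#\{\text{orbits of }g\}$ for $g\ne1$. Let $N_k(G;X)$ count the degree $d$ extensions of $k$ with group $G$ and discriminant of norm at most $X$. Consider two hypotheses.
\begin{enumerate}
\item[(H1)] For all $n$, $\ell$ and $\epsilon>0$, number fields $M$ of degree $n$ satisfy $|\mathrm{Cl}(M)[\ell]|\ll_{n,\ell,\epsilon}|\mathrm{disc}\,M|^\epsilon$.
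\item[(H2)] There is $\sigma_0<1$ such that no Dedekind zeta function vanishes for $\mathrm{Re}(s)>\sigma_0$.
\end{enumerate}

\begin{theorem}\label{thm:disc}
Assume \textup{(H1)} and \textup{(H2)}. Then $N_k(G;X)=X^{1/a(G)+o(1)}$ for every number field $k$ and every solvable transitive group $G$.
\end{theorem}

The upper bound under (H1) is due to Alberts \cite{Alb20}. The lower bound is the new part. Hypothesis (H2) follows from GRH. Zero-free half-planes for Dirichlet and Hecke $L$-functions have been announced in \cite{Ope,Liu}, but we do not use those preprints.

\subsection{Earlier methods}
Solvable extensions with prescribed local behavior were constructed by Neukirch \cite{Neu} when $|G|$ is prime to the number of roots of unity in $k$. Harpaz and Wittenberg \cite{HW} treated supersolvable groups, and Demeio \cite{Dem} recently treated all solvable groups. These are existence theorems. To count, we need solutions that use a bounded number of extra primes, of polynomial size, and that occur with the expected density.

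We borrow several ideas. The use of auxiliary primes with cyclic decomposition groups goes back to Scholz and Reichardt. We express obstructions as the arithmetic Chern--Simons invariants of Kim \cite{Kim}. The study of an obstruction through its higher differences is due to Smith \cite{Smi}, and Demeio \cite{Dem} applied it to embedding problems through a ``triple variation'' that corresponds to our Section \ref{ss:B}. Our separation of oscillating from constant terms is modeled on Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}. We do not use the theorems of Shafarevich or Demeio.

\section{A Lifting Theorem}\label{sec:statement}

\subsection{Notation and Assumptions}
Let $G$ be as in Theorem \ref{thm:twisted}. Write $\Gamma_F=\Gal(\bar k/F)$, and write $\Gamma^\Sigma$ for the Galois group of the maximal extension of $k$ unramified outside $\Sigma$. Put $\e(z)=e^{2\pi iz}$.

\begin{itemize}
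\item (Groups) Put $E=G\rtimes\Gamma$, so that cocycles correspond to sections $\Gamma\to E$. A section is \emph{unramified} at a place if its cocycle is trivial on inertia there. Fix a maximal chain $G=G_0\supset\cdots\supset G_r=1$ of normal subgroups of $E$, and put $E_j=E/G_j$. Each $V_j=G_j/G_{j+1}$ is a simple $E_j$-module of prime exponent. Fix a set-theoretic section $w\mapsto\widetilde w$ of each map $G_j\to V_j$.

\item (Cochains) Cochains are continuous, inhomogeneous and normalized. Let $\mu$ be the group of roots of unity in $\bar k$, written additively, and put $V^*=\Hom(V,\mu)$. Fix an isomorphism of abstract groups $\mu\cong\Q/\Z$. We use that $H^2(\cdot,\mu)$ is the Brauer group and $H^3(\cdot,\mu)=0$, both for $k$ and for its completions.

Let $F/k$ be finite and Galois, with $\Gamma_F$ acting trivially on $G$. A cochain has \emph{level $F$} if it is inflated from the quotient by $\Gamma_F$ and its values are fixed by $\Gamma_F$.

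\item (Framings) Let $D_v\subset\Gamma$ be a decomposition group at $v$. For a finite set $T$ of places, let $\Pi_T$ be the free profinite product of $\Gamma$ and the free profinite group on symbols $y_v$, $v\in T$. It maps to $\Gamma$ by killing the $y_v$. Define $\iota_v:D_v\to\Pi_T$ by $g\mapsto y_v^{-1}gy_v$ for $v\in T$, and by the inclusion for $v\notin T$. Restriction from $\Pi_T$ to $\Gamma$ is an isomorphism on cohomology in degrees $\ge2$, and likewise with $\Gamma^\Sigma$ in place of $\Gamma$ \cite[\S4.1]{NSW}.

\item (Chern--Simons invariants) Let $\Omega\in Z^3(\Pi_T,\mu)$ be unramified outside a finite set $T\sqcup Q$. Suppose that cochains $b_v$ with $db_v=\iota_v^*\Omega$ are given for $v\in T\sqcup Q$. At every other place choose such a $b_v$ that is unramified. It is unique up to a coboundary, since $\widehat\Z$ has cohomological dimension one. Choose $c$ with $dc=\Omega$ and put
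\[
\CS(\Omega;b_T,b_Q):=\sum_v\inv_v(b_v-\iota_v^*c)\in\Q/\Z.
\]
By reciprocity this does not depend on $c$. The terms outside $T\sqcup Q$ do not depend on the choice of $D_v$, because conjugation changes $c$ by a coboundary and an unramified cochain. The invariant is additive. It vanishes on $(d\gamma;\iota_v^*\gamma)$ whenever $\gamma$ is unramified outside $T\sqcup Q$.
\end{itemize}

Call $\beta\in C^2(E,\mu)$ \emph{$j$-admissible} if $d\beta$ is inflated from $E_j$. The theorem below provides fields $F_0\supseteq\cdots\supseteq F_{r-1}$, and finite groups $B_j$ of $j$-admissible cochains of level $F_j$, with $B_r=0$. Let $S$ be any finite set containing the infinite places, the primes dividing $|G|\cdot\#\mu(F_0)$, and the primes ramified in $F_0$.

\begin{itemize}
\item (Solutions) A \emph{$j$-solution} $(T,x,\bar s)$ consists of a finite set $T\supseteq S$, local sections $x_v:D_v\to E$ for $v\in T$, and a section $\bar s:\Gamma\to E_j$. We require that $\bar s$ is unramified outside $T$ and that $\bar s|_{D_v}\equiv x_v \pmod{G_j}$. We also require that the values of its cocycle on inertia groups outside $S$ generate $G/G_j$. The solution is \emph{balanced} if
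\[
o_\beta:=\CS(\bar s^*d\beta;x^*\beta)=0\qquad\text{for all }\beta\in B_j.
\]

\item (Lifts) Fix a $j$-solution with $j<r$, and let $V=V_j$ have exponent $\ell$. A \emph{lift} is a homomorphism $s:\Pi_T\to E_{j+1}$ that reduces to $\bar s$ and satisfies $s\iota_v\equiv x_v\pmod{G_{j+1}}$ for $v\in T$. In particular $s(y_v)\in V$.

\item (Marked primes) The map $\Gamma\to E_j/\Gamma_{F_j}$ induced by $\bar s$ is surjective, by the condition on inertia groups. Let $\Gamma_K$ be its kernel. A \emph{marked prime} $q$ is a prime of $K$ lying over a prime of $k$ that is outside $T$ and splits completely in $K$. At such a place we take $D_q\subset\Gamma_K$ above $q$, with a Frobenius element $\Fr_q$ and a tame inertia generator $\tau_q$. For $g\in\Gamma_K$ we regard $s(g)$ as an element of $V$.

\item (Regularity) Put $t=3(|V|-1)$. Let $\cQ_1,\dots,\cQ_t$ be finite sets of marked primes, lying over disjoint sets of primes of $k$. They are \emph{$\epsilon$-regular} if the following holds for every $i$. Let $L/K$ be finite, Galois, and unramified outside $T$ and the primes of $k$ below at most six members of $\cQ_1\cup\dots\cup\cQ_{i-1}$. Let $Z\le\Gal(L/K)$ be central, of exponent dividing $\ell$ and of index at most $|V|^2$. Then $|\cQ_i|/[L:K]\ge1/\epsilon$, and each element of $Z$ is the Frobenius of $(1+\vartheta)|\cQ_i|/[L:K]$ members of $\cQ_i$, for some $|\vartheta|\le\epsilon$.
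\end{itemize}

\subsection{The main theorem for one layer}

\begin{theorem}\label{thm:lift}
There are fields $F_j$, groups $B_j$ and constants $\epsilon_0,c_0>0$, depending only on $k$ and on $G$ with its action, with the following property. Let $(T,x,\bar s)$ be a balanced $j$-solution, and let $\cQ_1,\dots,\cQ_t$ be $\epsilon_0$-regular. Then there are at least
\[
c_0\,|\cQ_1|\cdots|\cQ_t|
\]
pairs $(Q,s)$ such that:
\begin{enumerate}[(a)]
\item $Q\in\prod\cQ_i$, and $s$ is a lift whose ramification outside $T$ is exactly $Q$;
\item $s|_\Gamma$ belongs to a balanced $(j+1)$-solution on $T\cup Q$, whose local section at $v\in T$ is $\widetilde{s(y_v)}\,x_v\,\widetilde{s(y_v)}^{-1}$.
\end{enumerate}
\end{theorem}

The essential feature is that $t$ and $c_0$ do not depend on $T$ or on the class group of $K$.

\subsection{Summary of the proof of Theorem \ref{thm:lift}}
Poitou--Tate duality counts the lifts with prescribed inertia at $Q$. We need those whose decomposition groups at $Q$ are cyclic, and whose invariants $o_\beta$ vanish. We detect both conditions with a bounded set of characters. The Hochschild--Serre filtration sorts these characters into five types, and four types cancel on average. A character of the fifth type is an invariant of $\bar s$ alone. We put that invariant into $B_j$, so the character is identically $1$.

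\section{Normal forms and duality}\label{sec:algebra}

\subsection{The Hochschild--Serre filtration}
Let $P$ be a profinite group acting on $\mu$, and let $W$ be a finite abelian normal subgroup acting trivially. Let $\cF^p$ consist of the cochains that depend on their first $p$ arguments only modulo $W$. Normalized cochains in $\cF^1$ vanish on $W$. For a $2$-cocycle $z$ on $W$, put $[z](w,w')=z(w,w')-z(w',w)$. This identifies $H^2(W,\mu)$ with the group of alternating forms on $W$.

\begin{lemma}\label{lem:HS}
Let $\omega\in Z^3(P,\mu)$.
\begin{enumerate}[(a)]
\item If $\omega|_W$ is a coboundary, then $\omega\in\cF^1+dC^2(P,\mu)$.
\item If $\omega\in\cF^1$, then
\[
\psi_\omega(g)(gw,gw'):=\omega(g,w,w')-\omega(g,w',w)
\]
is a $1$-cocycle on $P/W$ with values in alternating forms. If $\psi_\omega=0$, then $\omega\in\cF^2+d\cF^1$. For each alternating form $\lambda$ there is $b\in C^2(P,\mu)$ with $db\in\cF^1$, $[b|_W]=\lambda$ and $\psi_{db}(g)=g\lambda-\lambda$.
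\item If $\omega\in\cF^2$, then $\eta_\omega(g,h)(gh\cdot w):=\omega(g,h,w)$ defines $\eta_\omega\in Z^2(P/W,W^*)$, and
\begin{equation}\label{eq:affine}
\omega(g,h,wh')=\omega(g,h,h')+\omega(g,h,w).
\end{equation}
If $\eta_\omega$ is a coboundary, then $\omega+db$ is inflated from $P/W$ for some $b\in\cF^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Hochschild and Serre \cite[Ch.~II]{HS} show that $H^{p+q}(\cF^p/\cF^{p+1})\cong C^p(P/W,H^q(W,\mu))$, with the first differential equal to the coboundary. They filter by the last arguments, and reversing the bar complex exchanges the two conventions. The profinite case follows by taking direct limits. Parts (a) and (b) are the cases $(p,q)=(0,3)$, $(1,2)$ and $(0,2)$.

In (c), the equation $d\omega(g,h,w,h')=0$ gives \eqref{eq:affine}, and $d\omega(g,h,h',w)=0$ gives the cocycle identity for $\eta_\omega$. Choose $u\in C^1(P,W)$ with $u(wg)=w+u(g)$. Then $du$ is inflated from $P/W$, and so is $\omega-\eta_\omega\cup u$. If $\eta_\omega=d\kappa$, take $b=-\kappa\cup u$.
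\end{proof}

\subsection{Higher differences}
Put $H=E_{j+1}$ and $V=V_j$, and let $\omega\in Z^3(H,\mu)$. The group $V^d\rtimes H$ carries tautological cocycles $\chi_1,\dots,\chi_d$ with values in $V$. Let $r_i$ be the endomorphism that kills the $i$-th copy of $V$, and call its image a \emph{face}. The operator $\mathsf P=\prod_i(1-r_i^*)$ is an idempotent that commutes with the coboundary, and its image vanishes on every face.

Let $\Delta^d\omega$ be $\mathsf P$ applied to the pullback of $\omega$ under $(w_1,\dots,w_d,h)\mapsto(w_1+\dots+w_d)h$. Also put
\[
\Theta_\omega(w_1,w_2,w_3)=\sum_{\pi\in S_3}\mathrm{sgn}(\pi)\,\omega(w_{\pi1},w_{\pi2},w_{\pi3}).
\]
This is the value of $\omega|_V$ on a Pontryagin product, so it is an invariant alternating trilinear form.

\begin{lemma}\label{lem:diff}
\begin{enumerate}[(a)]
\item If $\omega\in\cF^1$ with respect to $V$, then $\Delta^2\omega=\psi_\omega\cup\chi_1\cup\chi_2+d\gamma$, where $\gamma$ vanishes on the faces and on $V^2\times V$.
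\item For any $\omega$, we have $\Delta^3\omega=\Theta_\omega\cup\chi_1\cup\chi_2\cup\chi_3+d\gamma$, where $\gamma$ vanishes on the faces.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case let $\Omega$ be $\Delta^d\omega$ minus the cup product, so that $\mathsf P\Omega=\Omega$. In (a), filter by $W=V^2\times V$. In (b), filter by $W=V^3$, the three new copies of $V$. The operator $\mathsf P$ preserves the filtration, and by \eqref{eq:affine} it kills every cocycle in $\cF^2$.

In (a), $\Delta^2\omega$ and the cup product both lie in $\cF^1$. Both have as their $\psi$ the form $(w,w')\mapsto\psi_\omega(w_1,w_2')+\psi_\omega(w_2,w_1')$. Hence $\Omega\in\cF^2+d\cF^1$, and applying $\mathsf P$ gives $\Omega=d\gamma$ with $\gamma\in\mathsf P\cF^1$.

In (b), the K\"unneth formula gives $\mathsf PH^2(W,\mu)=0$ and $\mathsf PH^3(W,\mu)=\Hom(V^{\otimes3},\mu)$. The second isomorphism is evaluation on products of three $1$-cycles, one from each copy of $V$. On these, $\Delta^3\omega$ and the cup product both give $\Theta_\omega$. So $\Omega|_W$ is a coboundary. Now use parts (a) and (b) of Lemma \ref{lem:HS} in turn, applying $\mathsf P$ after each.
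\end{proof}

\subsection{Duality}
We first record a local formula. Let $z$ be a $\mu$-valued $2$-cocycle on a finite abelian group $A$, and let $h:D_q\to A$ be tame. If $k_q$ contains enough roots of unity in terms of $A$ and $z$, then
\begin{equation}\label{eq:local}
\inv_q(h^*z)=[z]\bigl(h(\Fr_q),h(\tau_q)\bigr).
\end{equation}
Here $\tau_q$ is normalized using our isomorphism $\mu\cong\Q/\Z$. Indeed, $z$ is cohomologous to a bilinear cocycle, and for those \eqref{eq:local} is the formula for the tame symbol. In particular the invariant vanishes when $A$ is cyclic.

Fix a $j$-solution. A \emph{twist} is a cocycle $\chi\in Z^1(\Pi_T,V)$ with $\iota_v^*\chi=0$ for all $v\in T$. Twists act simply transitively on lifts, and we write the action as $s+\chi$. Let $\cX$ be the finite group of twists unramified outside $T$, and put $\cS=H^1(\Gamma^T,V^*)$. Fix $u\in C^1(H,V)$ of level $F_j$ with $u(wh)=w+u(h)$. Then $\theta=du$ is inflated from $E_j$. For $\xi\in\cS$ put
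\[
o(\xi)=\CS(-\xi\cup\bar s^*\theta;\ \xi\cup x^*u).
\]
Sets of marked primes below are understood to lie over distinct primes of $k$.

\begin{lemma}\label{lem:PT}
\begin{enumerate}[(a)]
\item We have $|\cX|\ge|\cS|$.
\item Let $Q$ be a finite set of marked primes, and let $w_q\in V$ for $q\in Q$. There is a lift unramified outside $T\cup Q$ with $s(\tau_q)=w_q$ if and only if
\[
o(\xi)+\sum_{q\in Q}\xi(\Fr_q)(w_q)=0\qquad\text{for all }\xi\in\cS.
\]
\item Let $R$ be a finite set of marked primes, and let $\varepsilon_q\in V^*$ for $q\in R$. Let $\eta\in Z^2(\Pi_T,V^*)$ be unramified outside $T\cup R$ and vanish on $D_q$ for $q\in R$. Consider the twists $\chi$ that are unramified at $R$, and that ramify outside $T$ only at marked primes where $\eta$ vanishes. For these put
\[
\Lambda(\chi)=\CS(\eta\cup\chi;0,0)+\sum_{q\in R}\varepsilon_q(\chi(\Fr_q)).
\]
Either $\Lambda$ is nonzero on $\cX$, or $\eta=d\kappa$ for some $\kappa$ unramified outside $T\cup R$ with
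\[
\kappa(\tau_q)=-\varepsilon_q\quad(q\in R),\qquad \Lambda(\chi)=-\sum_{q\notin R}\kappa(\Fr_q)(\chi(\tau_q)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use Poitou--Tate duality in the form of perfect pairings
\[
H^i(\Gamma^\Sigma,V^*)\times H^{3-i}_c(\Gamma^\Sigma,V)\to\Q/\Z;
\]
see \cite[\S5.4]{Nek} and \cite[\S8.6]{NSW}. The group $H_c$ is computed by the cone of restriction to the $D_v$, $v\in\Sigma$, and the pairing is $\CS$ of the cup product. An element of $\cX$ is a cocycle on $\Gamma^T$ together with a trivialization $\pm\chi(y_v)$ at each $v\in T$. In other words, it is a $1$-cocycle of the cone.

(a) Let $h$ be the number of classes in $H^1(\Gamma^T,V)$ that are trivial at every $v\in T$. Then
\[
|\cX|=\frac{h\,|V|}{|H^0(k,V)|}\prod_{v\in T}|H^0(k_v,V)|.
\]
By the Greenberg--Wiles formula \cite[8.7.9]{NSW}, this equals $|\cS||V|/|H^0(k,V^*)|\ge|\cS|$.

(b) The map $s\mapsto f=s^*u$ identifies lifts with the cochains $f$ satisfying $df=\bar s^*\theta$ and $\iota_v^*f=x_v^*u$. So the obstruction to a lift unramified outside $T$ is the class of $(\bar s^*\theta,x^*u)$ in $H^2_c(\Gamma^T,V)$, and this class pairs with $\xi$ to give $o(\xi)$. Prescribing ramification $w_q$ at $q$ changes the obstruction by the image of $w_q$ under the connecting map. By \eqref{eq:local}, that image pairs with $\xi$ to give $\xi(\Fr_q)(w_q)$.

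(c) Suppose that $\Lambda$ vanishes on $\cX$. Consider the elements of $\cX$ that vanish on $D_q$ for all $q\in R$. Together with changes of trivialization at $R$, they generate $H^1_c(\Gamma^{T\cup R},V)$. Those changes pair trivially with $\eta$, since $\eta$ vanishes on $D_q$. Hence $\eta=d\kappa$ with $\kappa$ unramified outside $T\cup R$. Taking $c=\kappa\cup\chi$ and using \eqref{eq:local} gives
\[
\Lambda(\chi)=\sum_{q\in R}(\kappa(\tau_q)+\varepsilon_q)(\chi(\Fr_q))-\sum_{q\notin R}\kappa(\Fr_q)(\chi(\tau_q)).
\]
The first sum vanishes on $\cX$. By the Poitou--Tate sequence, some cocycle on $\Gamma^{T\cup R}$ therefore takes the value $\kappa(\tau_q)+\varepsilon_q$ at $\tau_q$ for each $q\in R$. Subtract it from $\kappa$.
\end{proof}

\section{Proof of the Lifting Theorem via Averaging}

\subsection{The choice of $F_j$ and $B_j$}\label{ss:types}
We construct these by descending induction, before any solution is given. Suppose that $B_{j+1}$ has been chosen. Let $w_1,\dots,w_t$ be a list of the nonzero elements of $V$, written out three times in succession. Every ordered triple of nonzero elements then occurs at increasing positions.

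A \emph{mode} is a tuple $(\beta,\alpha_1,\dots,\alpha_t)$ with $\beta\in B_{j+1}$, $\alpha_i\in V^*$ and $\alpha_i(w_i)=0$. Put $\omega=d\beta\in Z^3(H,\mu)$. We sort the modes into five types.

\smallskip\noindent\textbf{Type A.} The class of $\omega$ is nonzero on some $\langle w_i\rangle$.

\smallskip\noindent\textbf{Type B.} The mode is not of type A, and $\Theta_\omega\ne0$.

\smallskip
By the K\"unneth formula, $H_3(V,\Z)$ is generated by triple Pontryagin products and the images of the groups $H_3(\langle w\rangle,\Z)$. So for every remaining mode $\omega|_V$ is a coboundary. Choose $b_1\in C^2(H,\mu)$, depending only on $\beta$, with $\omega_1:=\omega+db_1\in\cF^1$. Put $\beta_1=\beta+b_1$ and $\psi=\psi_{\omega_1}$. For $i<l$ and $\sigma\in E_j$, define
\begin{equation}\label{eq:c}
c_{il}(\sigma)=(\sigma\alpha_i)(w_l)+\psi(\sigma)(\sigma w_i,w_l)+\alpha_l(\sigma w_i).
\end{equation}

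\smallskip\noindent\textbf{Type C.} Some $c_{il}(\sigma)$ is nonzero.

\smallskip
Suppose instead that all $c_{il}(\sigma)$ vanish. Taking $\sigma=1$ gives $\alpha_i(w_l)=-\alpha_l(w_i)$ for $i\ne l$. Each nonzero element occurs three times in the list, so $\alpha_i$ depends only on $w_i$. Thus $\alpha_i=\lambda(w_i,\cdot)$ for an alternating form $\lambda$, and \eqref{eq:c} now says that $\psi(\sigma)=\lambda-\sigma\lambda$.

By Lemma \ref{lem:HS}(b), there is $b_2\in C^2(H,\mu)$ with $[b_2|_V]=\lambda$ and $\omega_2:=\omega_1+db_2\in\cF^2$. Put $\beta_2=\beta_1+b_2$ and $\eta=\eta_{\omega_2}$.

\smallskip\noindent\textbf{Type D.} The class of $\eta$ in $H^2(E_j,V^*)$ is nonzero.

\smallskip\noindent\textbf{Type E.} The class of $\eta$ is zero. Then Lemma \ref{lem:HS}(c) gives $b_3\in\cF^1$ such that $\beta_3=\beta_2+b_3$ is $j$-admissible.

\smallskip
There are finitely many modes. Choose $F_j$, containing $F_{j+1}$ if $j<r-1$, so that all the cochains above have level $F_j$. We include here $u$, and the cochains $\gamma$ that Lemma \ref{lem:diff} attaches to the $\omega_1$ and the $\omega$. Enlarge $F_j$ so that it contains $\mu_{|G|}$ and enough roots of unity for the finitely many cocycles to which we apply \eqref{eq:local}.

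Finally, let $B_j$ be generated by the $\beta_3$ of the modes of type E, together with the cochains $\xi\cup u$ for $\xi\in Z^1(E_j/\Gamma_{F_j},V^*)$. The latter are $j$-admissible because $d(\xi\cup u)=-\xi\cup\theta$.

\subsection{Counting all lifts}
Fix a balanced $j$-solution and $\epsilon$-regular sets $\cQ_i$, with $\epsilon$ small. In this section implied constants depend only on $k$ and $G$. Put $\cS_0=H^1(\Gal(K/k),V^*)\subseteq\cS$ and $\cA=\Hom(\cS/\cS_0,\mu)$. Define homomorphisms
\[
\cl_i:\Gamma_K\to\cA,\qquad \cl_i(g)(\xi)=\xi(g)(w_i).
\]
The $\Gamma$-module $V^*$ is simple, because $\Gamma$ surjects onto $E_j/\Gamma_{F_j}$. Hence:
\begin{equation}\label{eq:simple}
\text{an equivariant homomorphism }\Gamma_K\to V^*\text{ whose values all kill $w_i$ is zero.}
\end{equation}
It follows that $\cl_i$ is surjective. We call $\cl_i(\Fr_q)$ the \emph{class} of $q\in\cQ_i$.

A \emph{configuration} is a triple $(Q,s,\nu)$. Here $Q=(q_i)\in\prod\cQ_i$, the lift $s$ is unramified outside $T\cup Q$ with $s(\tau_{q_i})=w_i$, and $\nu\in\{0,\dots,\ell-1\}^t$.

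Since the solution is balanced, $o(\xi)=0$ on $\cS_0$, and so $o\in\cA$. By Lemma \ref{lem:PT}(b), a tuple $Q$ occurs in a configuration exactly when its classes sum to $-o$. It then has $|\cX|\ge|\cA|$ lifts. Regularity gives
\begin{equation}\label{eq:mass}
\#\{(Q,s)\}\ge(1-O(\epsilon))\,|\cQ_1|\cdots|\cQ_t|.
\end{equation}

\subsection{Detecting the good configurations}
Call a configuration \emph{cyclic at $q_i$} if $s(\Fr_{q_i})=m_iw_i$ for some $0\le m_i<\ell$. In that case we lift $s|_{D_{q_i}}$ to a local section $x_{q_i}$ of $E$, whose cocycle is the tame homomorphism
\[
\tau_{q_i}\mapsto\widetilde w_i,\qquad\Fr_{q_i}\mapsto\widetilde w_i^{\,m_i+\ell\nu_i}.
\]
If the configuration is cyclic at every $q_i$, put
\[
O_\beta=\CS(s^*\omega;\ x_T^*\beta,\ x_Q^*\beta)\qquad(\beta\in B_{j+1}).
\]
Call the configuration \emph{good} if moreover every $O_\beta$ vanishes.

A good configuration satisfies condition (b) of Theorem \ref{thm:lift}. The inertia groups at $Q$ generate $V$, so we have a $(j+1)$-solution, and it remains to check that its invariant $o_\beta$ is $O_\beta$. For $v\in T$, put $g_v=\widetilde{s(y_v)}$. Lift $s$ on the free product of $D_v$ and $\langle y_v\rangle$ to a homomorphism $\widetilde x$ into $E$, using $g_vx_vg_v^{-1}$ on $D_v$ and sending $y_v\mapsto g_v$. Then $\widetilde x^*\beta-c$ is a $2$-cocycle. Its restrictions to the conjugate subgroups $D_v$ and $\iota_vD_v$ have the same invariant, and these are the terms at $v$ in $o_\beta$ and $O_\beta$.

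We now extend $O_\beta$ to all configurations. For $\beta$ of type A or B, at a noncyclic $q_i$ we replace $x_{q_i}^*\beta$ by any trivialization of $s^*\omega|_{D_{q_i}}$ that depends only on $q_i$ and $s|_{D_{q_i}}$. For every other $\beta$ we put
\begin{equation}\label{eq:O}
O_\beta=\CS(s^*\omega_1;\ x_T^*\beta_1,\ 0).
\end{equation}
This agrees with the earlier definition on cyclic configurations. Indeed, adding $b_1$ to $\beta$ does not change the invariant. Moreover $x_{q_i}^*\beta_1$ is pulled back from a cocycle on the cyclic group $\langle\widetilde w_i\rangle$, so its invariant is zero by \eqref{eq:local}.

For a mode, put
\[
M=O_\beta+\sum_i\alpha_i(s(\Fr_{q_i})).
\]
The average of $\e(M)$ over all modes is the indicator function of the good configurations. We will prove three statements.
\begin{itemize}
\item The modes of type A contribute zero in total.
\item For a mode of type E, $M$ is identically zero.
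\item For a mode of type B, C or D, the mean of $\e(M)$ is $O(\epsilon^{1/4})$.
\end{itemize}
The zero mode has $M=0$, and the number of modes is bounded. So for small $\epsilon$ the good configurations form a proportion $\gg1$ of all configurations. With \eqref{eq:mass}, this proves Theorem \ref{thm:lift}.

\subsection{Type A}
Fix $\beta$ with $\omega$ nontrivial on $\langle w_i\rangle$. Summing over the $\alpha$'s leaves only the configurations that are cyclic everywhere. Write $g=\widetilde w_i$, and let $A$ be the group of pairs in $\langle g\rangle^2$ that are congruent modulo $G_{j+1}$. The difference of the two pullbacks of $\beta$ to $A$ is a cocycle. By \eqref{eq:local}, changing $\nu_i$ from $0$ to $\nu_i$ adds $\nu_i\delta$ to $O_\beta$, where
\[
\delta=\beta(g^\ell,g)-\beta(g,g^\ell)=-\sum_{n=0}^{\ell-1}d\beta(g,g^n,g)=-\sum_{n=0}^{\ell-1}\omega(w_i,nw_i,w_i).
\]
The last sum is the value of $\omega$ on the standard generator of $H_3(\langle w_i\rangle,\Z)$. So $\delta$ has order $\ell$, and the sum of $\e(O_\beta)$ over $\nu_i$ vanishes.

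\subsection{Type E}
For a mode of type D or E, \eqref{eq:local} gives
\[
\inv_{q_i}(s^*b_2)=\lambda(s(\Fr_{q_i}),w_i)=-\alpha_i(s(\Fr_{q_i})).
\]
Adding $b_2$ in \eqref{eq:O} therefore gives
\begin{equation}\label{eq:M2}
M=\CS(s^*\omega_2;\ x_T^*\beta_2,\ 0).
\end{equation}
In type E we may also add $b_3$, which vanishes on $V$. Since $s^*d\beta_3=\bar s^*d\beta_3$, we get $M=o_{\beta_3}$. This is zero because the solution is balanced.

\subsection{Independent variables}\label{ss:var}
For the remaining types we fix $\nu$ and the classes of $q_1,\dots,q_t$. We also fix one configuration $(Q^0,s^0)$ with these classes. Let $\mathcal Y_i$ be the set of pairs $\pi=(q,\chi)$, where $q\in\cQ_i$ has the given class and $\chi$ is a twist with $\chi(\tau_q)=w_i$, $\chi(\tau_{q_i^0})=-w_i$ and no other ramification outside $T$. By Lemma \ref{lem:PT}(b), the twists attached to a given $q$ form a coset of $\cX$. The map
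\[
\bigl((q_i,\chi^{(i)})\bigr)_i\longmapsto\Bigl(Q,\ s^0+\sum_i\chi^{(i)}\Bigr)
\]
has fibers of constant size, so we may average over $\prod\mathcal Y_i$ instead.

Here and below we omit the terms in which two of the marked primes under consideration lie over the same prime of $k$. Every class contains $\gg1/\epsilon$ primes, so this changes each mean by $O(\epsilon)$.

We use regularity in the following form. Let $L$ and $Z$ be as in its definition, with $\cl_i$ factoring through $\Gal(L/K)$. Let $f:Z\to\Q/\Z$ be a homomorphism, and let $\mathcal Z\subseteq Z$ lie in one fiber of $\cl_i$. If $\mathcal Z$ is stable under multiplication by an element on which $f$ is nonzero, then
\begin{equation}\label{eq:cancel}
\sum_{q\in\cQ_i,\ \Fr_q\in\mathcal Z}\e(f(\Fr_q))\ll\epsilon\,|\cQ_i|/|\cA|.
\end{equation}

\subsection{Type D}
We vary only $\pi_1$. If two values of $\pi_1$ differ by the twist $\chi$, then \eqref{eq:affine} and \eqref{eq:M2} show that their values of $M$ differ by $\CS(\bar s^*\eta\cup\chi;0,0)$. Apply Lemma \ref{lem:PT}(c) with $R=\emptyset$. In the first alternative, the sum over each coset of $\cX$ vanishes. In the second, $M$ equals a constant minus $\kappa(\Fr_{q_1})(w_1)$, where $d\kappa=\bar s^*\eta$.

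Since $\eta$ is inflated from $\Gal(K/k)$, the restriction $\kappa|_{\Gamma_K}$ is an equivariant homomorphism. We claim that $g\mapsto\kappa(g)(w_1)$ is nonzero on $\ker\cl_1$. If not, it equals $g\mapsto\xi(g)(w_1)$ for some $\xi\in\cS$. By \eqref{eq:simple}, $\kappa-\xi$ then vanishes on $\Gamma_K$, so its restriction to $\Gamma$ factors through $\Gal(K/k)$. This makes $\eta$ a coboundary, contrary to the definition of type D. So \eqref{eq:cancel} applies, and the mean is $O(\epsilon)$.

\subsection{Type C}
Choose $i<l$ and $\sigma\in\Gamma$ with $c_{il}(\bar s(\sigma))\ne0$. Fix all variables except $\pi_i$ and $\pi_l$. By Cauchy--Schwarz,
\[
|\mathbb E\,\e(M)|^2\le\mathbb E_{\pi_i,\pi_i'}\,\mathbb E_{\pi_l}\,\e(\Delta M),\qquad \Delta M(\pi_l):=M(\pi_i,\pi_l)-M(\pi_i',\pi_l).
\]
Fix $\pi_i$ and $\pi_i'$, with primes $q$ and $q'$, and let $\chi_1$ be the difference of their twists. Let $\chi_2$ be the difference of the twists of $\pi_l$ and $\pi_l'$.

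We apply Lemma \ref{lem:diff}(a) to \eqref{eq:O}. The cochain $\gamma$ contributes nothing. It vanishes at the places of $T$ because the twists vanish there, and at marked primes because it vanishes on $V^2\times V$. Hence
\begin{align*}
\Delta M(\pi_l)-\Delta M(\pi_l')={}&\CS(\psi\cup\chi_1\cup\chi_2;0,0)+\alpha_i(\chi_2(\Fr_q))-\alpha_i(\chi_2(\Fr_{q'}))\\
&+\alpha_l(\chi_1(\Fr_{q_l}))-\alpha_l(\chi_1(\Fr_{q_l'})).
\end{align*}
Apply Lemma \ref{lem:PT}(c) with $\eta=\psi\cup\chi_1$, $R=\{q,q'\}$ and $\varepsilon_q=-\varepsilon_{q'}=\alpha_i$. In the first alternative the mean over $\pi_l$ vanishes. In the second, $\Delta M$ equals a constant plus $f(\Fr_{q_l})$, where
\[
f(g)=-\kappa(g)(w_l)+\alpha_l(\chi_1(g)).
\]
This is a homomorphism on $\Gamma_K$, unramified outside $T\cup R$.

We evaluate $f$ at $g=\sigma\tau_q\sigma^{-1}$. The equation $d\kappa=\psi\cup\chi_1$ gives
\[
\kappa(g\sigma)=\kappa(g)+\kappa(\sigma),\qquad \kappa(\sigma\tau_q)=\kappa(\sigma)+\sigma\kappa(\tau_q)-\psi(\sigma)(\sigma w_i,\cdot).
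\]
Since $g\sigma=\sigma\tau_q$ and $\kappa(\tau_q)=-\alpha_i$, we find $f(g)=c_{il}(\bar s(\sigma))\ne0$. On the other hand $\cl_l(g)=0$, because $\cS$ is unramified at $q$. So \eqref{eq:cancel} applies, and the mean of $\e(M)$ is $O(\epsilon^{1/2})$.

\subsection{Type B}\label{ss:B}
Choose three increasing positions at which $\Theta=\Theta_\omega$ is nonzero. To lighten notation call them $1,2,3$, and fix all the other variables. Partition the triples $(\pi_1,\pi_2,\pi_3)$ into $O(1)$ cells according to the values
\[
\chi^{(1)}(\Fr_{q_l})\quad(l\ne1),\qquad\chi^{(2)}(\Fr_{q_l})\quad(l\neq2),
\]
where $l$ runs over all $t$ positions. For each cell $C$, applying Cauchy--Schwarz twice gives
\[
|\mathbb E\,1_C\,\e(M)|^4\le\mathbb E_{\pi_1,\pi_1',\pi_2,\pi_2'}\,\mathbb E_{\pi_3}\,1_\square\,\e(\Delta_1\Delta_2M).
\]
Here $\Delta_1\Delta_2$ is the second difference, and $1_\square$ requires all four triples to lie in $C$.

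Fix the four outer variables, and let $\chi_1,\chi_2$ be the corresponding differences of twists. We may assume that $1_\square=1$ for some $\pi_3'$. The condition $1_\square=1$ then prescribes only the Frobenius of $q_3$ in an elementary abelian $\ell$-extension of $K$. That extension is unramified outside $T$ and $q_1,q_1',q_1^0,q_2,q_2',q_2^0$.

When $1_\square=1$, the twist $\chi_1$ vanishes on the decomposition groups at $q_2,q_2',q_3$ and the fixed $q_l$. Likewise $\chi_2$ vanishes at $q_1,q_1',q_3$ and the fixed $q_l$.

Compare such a $\pi_3$ with $\pi_3'$, and let $\chi_3$ be the difference of their twists. At every marked prime that occurs, one of $\chi_1,\chi_2$ vanishes. So in the third difference of $M$, the local trivializations and the $\alpha$-terms cancel in pairs. Each of these decomposition groups also maps into a face, as does $\iota_vD_v$ for $v\in T$. By Lemma \ref{lem:diff}(b),
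\[
\Delta_1\Delta_2M(\pi_3)-\Delta_1\Delta_2M(\pi_3')=\CS(\Theta\cup\chi_1\cup\chi_2\cup\chi_3;0,0).
\]
Apply Lemma \ref{lem:PT}(c) with $\eta=\Theta\cup\chi_1\cup\chi_2$, $R=\{q_1,q_1',q_2,q_2'\}$ and $\varepsilon_q=0$. In the first alternative the mean over $\pi_3$ vanishes, since $1_\square$ is invariant under $\cX$. In the second, $\Delta_1\Delta_2M$ equals a constant minus $\kappa(\Fr_{q_3})(w_3)$.

For $g,h\in\Gamma_K$ we have
\[
\kappa(gh)=\kappa(g)+\kappa(h)-\Theta(\chi_1(g),\chi_2(h),\cdot).
\]
Thus $(\chi_1,\chi_2,\kappa)$ is a homomorphism from $\Gamma_K$ to a central extension of $V^2$ by $V^*$. Let $L$ be the compositum of the field it defines with the abelian extensions that define the class and the cell conditions. The image $Z$ of $\ker\chi_1\cap\ker\chi_2$ in $\Gal(L/K)$ is central, of exponent dividing $\ell$ and of index at most $|V|^2$. It contains $\Fr_{q_3}$.

Multiplication by the commutator $[\tau_{q_1},\tau_{q_2}]$ preserves all the abelian conditions, while
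\[
\kappa([\tau_{q_1},\tau_{q_2}])(w_3)=-\Theta(w_1,w_2,w_3)\ne0.
\]
So \eqref{eq:cancel} applies, and the mean of $\e(M)$ is $O(\epsilon^{1/4})$. This completes the proof of Theorem \ref{thm:lift}. \qed

\section{Counting Solvable Number Fields}

We now prove Theorems \ref{thm:twisted} and \ref{thm:disc}. Enlarge $S$ to contain the given places, the primes ramified in $k'/k$, and the primes ramified over $\Q$. Write $N(T)$ for the product of the norms of the finite places in $T$.

Applying Theorem \ref{thm:lift} for $j=0,\dots,r-1$ uses $m=\sum_j3(|V_j|-1)$ auxiliary primes in total. We number them $1,\dots,m$ in the order in which they are chosen.

\subsection{Regular sets of primes}
Let $A$ be a large constant, and put $Y_i=X^{A^{i-m}/2}$ for $0\le i\le m$. We will start from a set $T_0$ with $N(T_0)\le Y_0$. The $i$-th auxiliary prime will have norm in $(z_i,2z_i]$, where $Y_i\le z_i\le Y_i^2$.

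\begin{lemma}\label{lem:regular}
Let $A$, and then $X$, be large enough. There is a set $\mathcal P$ of at most $m$ rational primes, none lying below $S$, with the following property. Suppose that $T_0$ and all earlier auxiliary primes avoid $\mathcal P$. Let $\cQ_i$ consist of the marked primes with norm in $(z_i,2z_i]$ that are not above $\mathcal P$. Then at every step these sets are $\epsilon_0$-regular, and $|\cQ_i|\gg z_i/\log z_i$.
\end{lemma}

\begin{proof}
Let $L$ and $Z$ be as in the definition of regularity for the $i$-th prime, and put $K'=L^Z$. Let $n=[K':\Q]$, which is bounded. Let $\mathcal D$ be the product of $n^n$, $|\mathrm{disc}\,K'|$, and the largest norm of a conductor of a character of $Z$. Both $\mathcal D$ and $[L:K]$ are at most $Y_{i-1}^C$, with $C$ independent of $A$.

Thorner and Zaman \cite[Theorem 1.4]{TZ} prove the following, with absolute constants $c_1,c_2>0$. For $z\ge\mathcal D^{c_1}$, the number of primes of $K$ of norm at most $z$ whose Frobenius is a given element of the central subgroup $Z$ equals
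\[
\frac{\Li(z)-\theta_1\Li(z^{\beta_*})}{[L:K]}\Bigl(1+O\bigl(e^{-c_2\log z/\log\mathcal D}+e^{-(c_2\log z/n)^{1/2}}\bigr)\Bigr).
\]
Here $|\theta_1|\le1$, and $\beta_*$ is a possible real zero of the $L$-function of a real character of $Z$. It is therefore a zero of $\zeta_{K''}$ for a field $K''\subseteq L$ with $[K'':K']\le2$.

Fix a small $c_3>0$, independent of $A$, and suppose that $\beta_*>1-c_3/\log Y_{i-1}$. By Stark \cite[Lemma 8]{Sta}, $\beta_*$ is then a zero of the zeta function of a quadratic subfield of $K''$. By the Landau--Page theorem, at most one quadratic field of discriminant $Y_{i-1}^{O(1)}$ has a zero in this range. For large $X$, that field ramifies at a rational prime not below $S$, since only finitely many quadratic fields fail to do so. Put one such prime into $\mathcal P$ for each $i$. Then $L$ is unramified over this prime, so the case does not occur.

Hence $z^{\beta_*-1}\le e^{-c_3A}$ for $z\ge Y_i$. The relative error in the formula is therefore as small as we wish once $A$ and $X$ are large. It remains to discard the primes that are not marked or that lie above $\mathcal P$. There are $O(z^{1/2})$ of these, which is negligible compared with $z/([L:K]\log z)$.
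\end{proof}

\subsection{Choosing the local data}
A \emph{datum} $D$ is a finite set of primes $p\notin S$, together with a ramified local section $x_p:D_p\to E$ at each of them. Let $|D|$ be the number of these primes, and let $N(D)$ be the product of their norms.

Let $x^0:\Gamma\to E$ be the trivial section, and use it at the places of $S$. Then $D$ defines a $0$-solution. Taking $c=(x^0)^*\beta$ shows that its invariants are
\begin{equation}\label{eq:additive}
o_\beta=\sum_{p\in D}\inv_p\bigl(x_p^*\beta-(x^0)^*\beta\bigr)\qquad(\beta\in B_0).
\end{equation}

\begin{lemma}\label{lem:data}
Summing over the balanced data that avoid $\mathcal P$ and satisfy $N(S)N(D)\le Y_0$, we have
\[
\sum_D\frac1{|G|^{|D|}N(D)}\gg(\log X)^{b(k,G)}.
\]
\end{lemma}

\begin{proof}
A ramified local section at $p\notin S$ consists of a nontrivial element of $G(-1)$ and an element of $E$ above $\Fr_p$ that fixes it. So there are $|G|\,n_p$ such sections, where $n_p$ is the number of nontrivial $G$-classes in $G(-1)$ fixed by $\Fr_p$. By the Chebotarev theorem and Burnside's lemma, $n_p$ has mean $b(k,G)$.

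Let $P_0$ be large and $\delta>0$ small. Consider the pairs $(p,x_p)$ with $p\notin S$ not above $\mathcal P$ and $P_0<Np\le Y_0^\delta$. To each pair attach an independent Poisson variable of mean $1/(|G|Np)$. The sum of the means is
\[
\Lambda=b(k,G)\log\log X+O_{P_0,\delta,A}(1).
\]
The resulting random multiset equals a given datum $D$, formed from these pairs, with probability $e^{-\Lambda}|G|^{-|D|}N(D)^{-1}$.

By \eqref{eq:additive}, each pair contributes an element of $\Hom(B_0,\Q/\Z)$, a group of some fixed order $n$. The numbers of chosen pairs that contribute each element are independent Poisson variables. The probability that a Poisson variable is divisible by $n$ is a positive continuous function of its mean, and it tends to $1/n$. So it is bounded below. Hence the contributions sum to zero with probability at least some $c_4>0$ depending only on $n$.

The probability that some prime is chosen twice is $O(1/P_0)$. By Markov's inequality, the probability that $N(S)N(D)>Y_0$ is $O(\delta)$. Choose $P_0$ and $\delta$ so that each of these is below $c_4/4$. The sum in the lemma is then at least $c_4e^\Lambda/2$.
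\end{proof}

\subsection{Proofs of the counting theorems}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Take a datum $D$ as in Lemma \ref{lem:data}. For $i<m$, let $z_i$ be any power of $2$ in $[Y_i,Y_i^2]$. Define $z_m$ by
\[
N(S)N(D)\prod_{i=1}^m2z_i=X.
\]
For large $A$ we have $Y_m\le z_m\le Y_m^2$. There are $\gg(\log X)^{m-1}$ choices of $(z_i)$.

Apply Theorem \ref{thm:lift} $r$ times, using Lemma \ref{lem:regular}. For each $D$ and $(z_i)$ we obtain
\[
\gg\prod_{i=1}^m\frac{z_i}{\log z_i}\gg\frac{X}{N(D)(\log X)^m}
\]
chains of lifts. Each chain ends in a cocycle $\rho$ with $\rad(\rho)\le X$ that is cohomologically trivial at $S$. Its values on inertia groups outside $S$ generate $G$, so it maps $\Gamma_{k'}$ onto $G$.

We bound the number of chains that end in a given $\rho$. The primes outside $S$ where $\rho$ ramifies determine, by their sizes, the primes of $D$, the auxiliary primes and the $z_i$. At $p\in D$, the section of $\rho$ equals $g_px_pg_p^{-1}$, where $g_p\in G$ is the product of the elements $\widetilde{s(y_p)}$ from the $r$ steps. The element $g_p$ determines each of these factors, and together with $\rho$ it determines $x_p$. There are $O(1)$ choices for the markings of the auxiliary primes, and for the values $s(y_v)$ at the places outside $D$. So $\rho$ arises from $O(|G|^{|D|})$ chains.

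By Lemma \ref{lem:data}, the number of cocycles is therefore
\[
\gg\frac X{\log X}\sum_D\frac1{|G|^{|D|}N(D)}\gg X(\log X)^{b(k,G)-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Give $G$ the trivial action, and choose $g\in G$ attaining $a=a(G)$. Let $p$ be a prime with $P<Np\le2P$ that splits completely in $F_0(\mu_n)$, for a fixed and sufficiently divisible $n$. Define $x_p$ by $\tau_p\mapsto g$ and $\Fr_p\mapsto1$. Every $\beta\in B_0$ restricts to a cocycle on $\langle g\rangle$. By \eqref{eq:local} and \eqref{eq:additive}, this one-prime datum is balanced.

Fix a small $\delta>0$. Let $\cQ_i$ be the set of marked primes with norm in $(z_i,2z_i]$, where $z_i=2^iP^\delta$. The fields $K'=L^Z$ in the definition of regularity have bounded degree and discriminant $P^{O(1)}$. Since $L/K'$ ramifies at boundedly many primes, class field theory and (H1) give $[L:K]=P^{o(1)}$. By (H2) and the explicit formula, every character $\chi$ of $Z$ satisfies
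\[
\sum_{N\mathfrak p\le z}\chi(\mathfrak p)=1_{\chi=1}\Li(z)+O\bigl(z^{\sigma_0}\log^2(Pz)\bigr).
\]
So the sets $\cQ_i$ are $\epsilon_0$-regular for large $P$.

Theorem \ref{thm:lift} now gives a $G$-extension with inertia type $g$ at $p$, whose other ramified primes have product $P^{O(\delta)}$. Its discriminant has norm $\ll P^{a+O(\delta)}$. There are $\gg P/\log P$ choices of $p$, and for small $\delta$ they give distinct fields. Letting $\delta\to0$ proves the lower bound.

For completeness we recall the argument for the upper bound \cite{Alb20}. An extension counted by $N_k(G;X)$ is unramified outside a set $T\supseteq S$ with $N(T)\ll X^{1/a}$. A homomorphism $\Gamma^T\to G/G_j$ has at most $|Z^1(\Gamma^T,V_j)|$ lifts to $G/G_{j+1}$. By class field theory and (H1), this is $\ll C^{|T|}N(T)^\epsilon\ll N(T)^{2\epsilon}$. Multiplying over $j$ and summing over $T$ gives $N_k(G;X)\ll X^{1/a+O(\epsilon)}$.
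\end{proof}

\end{document}
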